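\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[bookmarks=false]{hyperref}

\title{The Akemann-Ostrand property without biexactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
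\newcommand{\cU}{{\mathcal U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that $\SL_2(\Z[1/p])$, $\SL_2(\Z[\sqrt 2])$, and the irreducible cocompact lattices in finite products of groups $\SL_2$ over local fields have the Akemann-Ostrand property. Their von Neumann algebras satisfy condition (W$^*$AO) and are solid, although they are not biexact when there are at least two factors. Thus exactness and the Akemann-Ostrand property together do not imply biexactness, even for finitely presented linear groups, and neither this property nor solidity is preserved by measure equivalence. The proof rests on an entropy inequality for reversible Markov chains on the Stone-\v Cech boundary.
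\end{abstract}

\maketitle

\section{Introduction}

A finite von Neumann algebra is called solid when each of its diffuse subalgebras has amenable relative commutant. Ozawa \cite{Oz04} showed that $L\Gamma$ is solid if the countable group $\Gamma$ is exact and has the Akemann-Ostrand property (AO), meaning that the multiplication map
\[
C^*_\lambda \Gamma \odot C^*_\rho \Gamma \to \B(\ell^2\Gamma)/\K(\ell^2 \Gamma)
\]
is continuous for the minimal tensor norm. The property was first found for free groups \cite{AO75}. It is usually verified by proving biexactness, that is, amenability of the left-right action of $\Gamma \times \Gamma$ on $\partial \Gamma = \beta \Gamma \setminus \Gamma$. For an exact group, biexactness amounts to (AO) together with a u.c.p.\ lift of the multiplication map \cite[Lemma 15.1.4]{BO08}. Whether the lift comes for free has been an open question; see \cite{Ba23}.

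Ding and Peterson \cite{DP23} extended biexactness to von Neumann algebras, and showed that $\Gamma$ is biexact exactly when $L\Gamma$ is. For finite von Neumann algebras they obtained the implications
\begin{equation}\label{eq:chain}
\text{biexact} \implies \text{weakly exact and (W$^*$AO)} \implies \text{solid},
\end{equation}
where (W$^*$AO) is a von Neumann algebraic form of (AO) that is recalled in Section~\ref{sec:solid}. They also showed that certain Gaussian crossed products and $q$-Gaussian algebras are solid without being biexact. In both cases biexactness is ruled out through the failure of (W$^*$AO). Recently Wang \cite{Wa26} constructed finitely generated groups, some of them exact, that are not biexact and have solid von Neumann algebras. There solidity comes from deformation/rigidity theory, and (AO) is not addressed.

In this article we show that the first implication in \eqref{eq:chain} cannot be reversed, and that classical arithmetic groups are counterexamples. Let $F_1, \ldots, F_n$ be local fields. We call a discrete subgroup $\Gamma < \SL_2(F_1) \times \cdots \times \SL_2(F_n)$ \emph{irreducible} if its projection to each factor has finite kernel. Our main result (Theorems~\ref{thm:AO} and \ref{thm:solid}) is the following: \emph{if $\Gamma$ is irreducible, and if either $n \leq 2$ or $\Gamma$ has the rapid decay property, then $\Gamma$ has (AO), and $L\Gamma$ satisfies (W$^*$AO) and is solid.} This applies to each of the following groups:
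\begin{enumerate}
\item $\SL_2(\Z[1/p])$, for every prime $p$.
\item $\SL_2(\mathcal O)$, for the ring of integers $\mathcal O$ of any real quadratic field.
\item Irreducible cocompact lattices in $\SL_2(F_1) \times \cdots \times \SL_2(F_n)$, for any $n \geq 2$.
\end{enumerate}
All of these groups are exact. None is biexact, since each is measure equivalent to a product of nonamenable groups and biexactness is a measure equivalence invariant by a theorem of Sako \cite{Sa09}. It also follows that Sako's theorem has no analog for (AO) or for solidity: the factor $L(\PSL_2(\Z[1/p]))$ is solid, while $\PSL_2(\Z[1/p])$ is measure equivalent to $\mathbb F_2 \times \mathbb F_2$.

The closest earlier result on these algebras is due to Drimbe, Hoff, and Ioana \cite{DHI19}, who proved primeness for the factors of a class of irreducible lattices that includes $\PSL_2(\Z[1/p])$ and $\PSL_2(\Z[\sqrt 2])$. The study of (AO) through measures on $\partial \Gamma$ has been pursued by Bassi and R\u adulescu \cite{BR21, Ba23}. R\u adulescu's preprint \cite{Ra15} states a relative form of (AO), for the partial left-right action of $\PGL_2(\Z[1/p])$ on $\PSL_2(\Z)$. His preprint \cite{Ra11} asserts (AO) for $\SL_3(\Z)$, a case which is listed as open in the later papers \cite{BR21, Ba24}. We do not rely on any of these works.

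Since the action on $\partial \Gamma$ is not amenable, we estimate norms directly. Given a symmetric probability measure $\mu$ on $\Gamma \times \Gamma$, we choose in Section~\ref{sec:chain} a measure on $\partial \Gamma$ whose Koopman operator has the largest possible norm. This produces a reversible Markov chain. The norm is at most $\| \lambda(\mu) \|$ provided that the entropy of the path, given its starting point, does not exceed the information that the path carries about that point. In Section~\ref{sec:entropy} we prove this by showing that \emph{two} suitably coupled starting points of the same path almost determine the group element it reaches. The argument is in the spirit of Avez's inequality \cite{Av76}, Kaimanovich's ray criterion \cite{Ka00}, and the Ledrappier-Young theory \cite{LY85}. It works for every irreducible $\Gamma$ and every $n$.

The resulting bound concerns positive elements of the group algebra. In Section~\ref{sec:AO} we pass to arbitrary elements by the method of \cite{CHH88}, using rapid decay, or a substitute for it when $n = 2$. This is the only place where the additional hypothesis is needed. We have not been able to remove it, so our results do not decide (AO) for nonuniform lattices with three or more factors, such as $\SL_2(\Z[1/6])$. Nor do they cover $\SL_3(\Z)$.

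\section{Preliminaries and notation}

Throughout, $G_i = \SL_2(F_i)$, and $\Gamma < G_1 \times \cdots \times G_n$ is an infinite irreducible discrete subgroup. We write $\gamma^i$ for the coordinates of $\gamma \in \Gamma$. Until Section~\ref{sec:solid} we replace $\R$ by $\C$, so that each $F_i$ is $\C$ or is nonarchimedean. The group $\Lambda = \Gamma \times \Gamma$ acts on $\Gamma$, on $\partial \Gamma$, and on each $\M_2(F_i)$ by $(a, b) x = a x b^{-1}$. We let $\lambda$ denote the left-regular representation of the group at hand.

\subsection{Matrices over a local field}

Let $F$ be one of the fields $F_i$, with algebraic closure $\overline F$. We give $\overline F{}^2$ the Euclidean norm if $F = \C$ and the maximum norm otherwise, and we give matrices the operator norm. Then $|\det(u, v)| \leq \|u\| \|v\|$ for vectors, $|\det z| \leq \|z\|^2$ for $z \in \M_2(F)$, and $\|g^{-1}\| = \|g\| \geq 1$ for $g \in \SL_2(F)$. By Cramer's rule
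\begin{equation}\label{eq:cramer}
\det(u, v) w = \det(w, v) u + \det(u, w) v,
\end{equation}
so $\delta(u, v) = |\det(u, v)|$ is a pseudometric on unit vectors. Diameters of sets of unit vectors refer to $\delta$.

For each $g \in \SL_2(F)$ we fix a Cartan decomposition $g = h_1 \diag(t^{-1}, t) h_2$, where $h_1, h_2 \in \SL_2(F)$ are isometries and $|t| = \|g\|$. The unit vector $v_g = h_2^{-1} e_1$ satisfies $\| g v_g \| = \|g\|^{-1}$. By \eqref{eq:cramer} we have $\|g' v_g\| \leq \|g'\|^{-1} + \|g'\| \delta(v_g, v_{g'})$. Evaluating $g' g^{-1}$ on $h_1 e_1$ and $h_1 e_2$ therefore gives
\begin{equation}\label{eq:product}
\|g' g^{-1}\| \leq \|g\| \|g'\| \, \delta(v_g, v_{g'}) + \frac{\|g\|}{\|g'\|} + \frac{\|g'\|}{\|g\|}.
\end{equation}
As $\Gamma$ is discrete and the Haar measure of $\{ \|g\| \leq R \}$ grows polynomially in $R$, there is a constant $C$ with
\begin{equation}\label{eq:count}
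| \{ \gamma \in \Gamma \mid \|\gamma^i\| \leq R \text{ for all } i \} | \leq C R^C, \qquad R \geq 1.
\end{equation}

\begin{lem}\label{lem:directions}
Let $x, x' \in \SL_2(F)$ and $\eta, \theta > 0$.
\begin{enumerate}
\item If $\|x' - x\| \geq \theta$, then the set of unit vectors $v \in F^2$ with $\|(x' - x) v\| \leq \eta$ has diameter at most $2\eta/\theta$.
\item If $|\det(x' - x) \det(x' + x)| \geq \theta^2$, then the set of unit vectors $v \in F^2$ with $|\det(xv, x'v)| \leq \eta$ is covered by two sets of diameter at most $4 \eta/\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply $x' - x$ to \eqref{eq:cramer}. For (2), the quadratic form $Q(v) = \det(xv, x'v)$ has discriminant $\tr(x^{-1}x')^2 - 4 = -\det(x' - x) \det(x' + x)$. Write $Q(v) = c \det(v, u_1) \det(v, u_2)$ with unit vectors $u_1, u_2 \in \overline F{}^2$. The discriminant is then $c^2 \det(u_1, u_2)^2$, so $|c| \delta(u_1, u_2) \geq \theta$. One of the numbers $\delta(v, u_1)$, $\delta(v, u_2)$ is at least $\delta(u_1, u_2)/2$, and so the other is at most $2|Q(v)|/\theta$.
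\end{proof}

The quantity $\det(x' - x)$ is invariant under the left-right action. The next lemma shows that it controls the distance between two points that stay bounded when moved in two transverse directions.

\begin{lem}\label{lem:transverse}
Let $R \geq 1$ and $x, x', a_\pm, b_\pm \in \SL_2(F)$. Suppose that $x$, $x'$, $a_\pm x b_\pm^{-1}$, and $a_\pm x' b_\pm^{-1}$ have norm at most $R$, and that $\| a_+ a_-^{-1} \| \geq \|a_+\| \|a_-\| / R$. Then
\[
\|x' - x\| \leq 32 R^5 \left( |\det(x' - x)|^{1/2} + \|a_+\|^{-2} + \|a_-\|^{-2} \right).
\]
\end{lem}
\begin{proof}
Put $\tau = \|a_+\|^{-2} + \|a_-\|^{-2}$, $D = \det(x' - x)$, and $v_\pm = v_{a_\pm}$. The claim is clear if $\tau \geq 1/(2R)$. Otherwise \eqref{eq:product} gives $\delta(v_+, v_-) \geq 1/(2R)$.

Let $w = (x' - x) x^{-1}$. Then $\det w = D$, and $\det(1 + w) = 1$ gives $\tr w = -D$. Since $\|a_\pm w a_\pm^{-1}\| \leq 2R^2$, we have
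\[
|\det(v_\pm, w v_\pm)| = |\det(a_\pm v_\pm, (a_\pm w a_\pm^{-1}) a_\pm v_\pm)| \leq 2R^2 \tau.
\]
Hence the off-diagonal entries of $w$ in the basis $(v_+, v_-)$ have absolute value at most $4R^3\tau$. The diagonal entries are the roots of a polynomial $T^2 + DT + D'$ with $|D' - D| \leq 16 R^6 \tau^2$. As $|D| \leq 4R^2$, they have absolute value at most $|D| + |D'|^{1/2} \leq 3R|D|^{1/2} + 4R^3 \tau$. By \eqref{eq:cramer}, $\|w\|$ is at most $8R$ times the largest entry, and $\|x' - x\| \leq R \|w\|$.
\end{proof}

\subsection{Entropy}

We write $H$ for Shannon entropy, which is only applied to random variables with finitely many values, and $I$ for mutual information. We use the chain rule and the data processing inequality freely; see \cite{Gr11}. In particular,
\begin{equation}\label{eq:info}
I(W; Y' \mid Y) \leq I(W, Y; Y') = I(W; Y') + I(Y; Y' \mid W).
\end{equation}
An atom of a finite-valued random variable is a level set of positive probability.

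\begin{lem}\label{lem:clean}
For $q \in \N$ and $\eps > 0$ there exists $N$ with the following property. Suppose $W$ is a finite-valued random variable and $Y_1, \ldots, Y_q$ are countably-valued. Then there is a random variable $Z$ with at most $N$ values such that, on all atoms of $(W, Z)$ outside a set of probability at most $\eps$, each $Y_l$ either is a.s.\ constant or takes every value with conditional probability at most $\eps$.
\end{lem}
\begin{proof}
Start with $Z$ constant. If the conclusion fails, then for some $l$ there is a union of atoms, of probability more than $\eps/q$, on each of which $Y_l$ is nonconstant and takes some value with conditional probability more than $\eps$. Append to $Z$ one bit that splits each of these atoms according to whether $Y_l$ takes that value. The sum over $l$ of the probability of lying in an atom on which $Y_l$ is constant increases by at least $\eps^2/q$. This sum is at most $q$, so the procedure stops within $q^2/\eps^2$ steps.
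\end{proof}

\section{Reversible Markov chains on the Stone-\v Cech boundary}\label{sec:chain}

The Hellinger affinity of two Radon probability measures $m, m'$ on $\partial \Gamma$ is
\begin{equation}\label{eq:hellinger}
\mathcal A(m, m') = \int \sqrt{ \frac{dm}{d\nu} \frac{dm'}{d\nu} } \, d\nu = \inf_f \frac 12 \left( \int f \, dm + \int f^{-1} \, dm' \right),
\end{equation}
where $\nu = m + m'$ and $f$ ranges over the strictly positive continuous functions. The second formula follows by approximating $(dm'/dm)^{1/2}$. It shows that $\mathcal A$ is concave and weak$^*$ upper semicontinuous. We fix a finitely supported symmetric probability measure $\mu$ on $\Lambda$, and set
\[
\kappa = \kappa(\mu) = \max_m \sum_{s \in \Lambda} \mu(s) \mathcal A(m, sm).
\]
Our goal is to bound $\kappa$ from above, so we assume $\kappa > 0$. Let $\Lambda_0$ be the group generated by $\supp \mu$.

\begin{lem}\label{lem:ground}
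There is a Radon probability measure $m$ on $\partial \Gamma$ that is quasi-invariant and ergodic under $\Lambda_0$, and for which the cocycle $c(g, \xi) = \left( \frac{d (g^{-1} m)}{dm}(\xi) \right)^{1/2}$ satisfies $\sum_s \mu(s) c(s, \xi) = \kappa$ almost everywhere.
\end{lem}
\begin{proof}
The maximizers form a compact convex set. Let $m$ be an extreme point of it. Choose a $\Lambda_0$-quasi-invariant Radon probability measure $\nu \gg m$, with Koopman representation $\pi_\nu$. For a unit vector $\psi \in L^2(\nu)$, the number $\langle \pi_\nu(\mu) |\psi|, |\psi| \rangle$ is the value of our functional at $|\psi|^2 \nu$. Hence the self-adjoint operator $\pi_\nu(\mu)$ has norm $\kappa$, and $\psi = (dm/d\nu)^{1/2}$ satisfies $\pi_\nu(\mu) \psi = \kappa \psi$. In particular $\mu(s) \pi_\nu(s) \psi \leq \kappa \psi$, so $m$ is quasi-invariant. We may then take $\nu = m$ and $\psi = 1$, which gives the stated identity. If $E$ were an invariant set with $0 < m(E) < 1$, then $1_E$ and $1_{E^c}$ would also be eigenvectors for $\kappa$. Thus $m(\,\cdot \mid E)$ and $m(\,\cdot \mid E^c)$ would be maximizers, contradicting extremality.
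\end{proof}

Only countably many Borel functions on $\partial \Gamma$ will be used. Passing to the factor generated by them and their translates, we may treat $(\partial \Gamma, m)$ as a standard probability space.

Consider the Markov chain that moves from $\xi$ to $s\xi$ with probability $p(\xi, s) = \mu(s) c(s, \xi)/\kappa$. By the change of variables formula, the measure $p(\xi, s) \, dm(\xi)$ is invariant under $(\xi, s) \mapsto (s\xi, s^{-1})$. We thus obtain a stationary process $(X_l, S_l)_{l \in \Z}$, on a probability space $(\Omega, \bP)$, such that $X_l$ has law $m$ and $X_l = S_l X_{l - 1}$. It is reversible, in the sense that $(X_{-l}, S_{1 - l}^{-1})_l$ has the same law. It is ergodic because $m$ is. For $l < l'$ we write
\[
S_{(l, l']} = (S_{l + 1}, \ldots, S_{l'}), \qquad g_{(l, l']} = S_{l'} \cdots S_{l + 1} = (a_{(l, l']}, b_{(l, l']}),
\]
and we abbreviate $W_k = S_{(0, k]}$ and $g_k = (a_k, b_k) = g_{(0, k]}$. Let $\cF^+$ and $\cF^-$ be the $\sigma$-algebras generated by $(S_l)_{l > 0}$ and by $(S_l)_{l \leq 0}$. If $h$ denotes the entropy rate of $(S_l)_l$, then
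\begin{equation}\label{eq:rate}
H(W_k) = kh + o(k), \qquad H(W_k \mid \cF^-) = kh.
\end{equation}

\begin{lem}\label{lem:avez}
For every $k \geq 1$ we have
\[
2k \log \frac{\kappa}{\|\lambda(\mu)\|} \leq H(g_k \mid X_0) - I(W_k; X_0).
\]
\end{lem}
\begin{proof}
Given $X_0 = \xi$, a word $(s_1, \ldots, s_k)$ with product $g$ has probability $\kappa^{-k} \mu(s_1) \cdots \mu(s_k) c(g, \xi)$. So $W_k$ and $X_0$ are conditionally independent given $g_k$, whence $I(W_k; X_0) = H(g_k) - H(g_k \mid X_0)$. The variable $\log c(g_k, X_0)$ is bounded and changes sign under time reversal, so it has mean zero. Therefore
\[
H(g_k \mid X_0) = k \log \kappa - \E \log \mu^{*k}(g_k).
\]
Gibbs' inequality, applied to the probability measure $(\mu^{*k})^2 / \|\mu^{*k}\|_2^2$, gives
\[
H(g_k) \leq -2 \E \log \mu^{*k}(g_k) + 2 \log \|\mu^{*k}\|_2 \leq 2 H(g_k \mid X_0) - 2k \log \kappa + 2k \log \|\lambda(\mu)\|. \qedhere
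\]
\end{proof}

\subsection{Lyapunov exponents}

For a homomorphism $\sigma: \Lambda \to \SL_2(F)$, Kingman's theorem shows that $\frac 1k \log \|\sigma(g_k)\|$ converges a.s.\ to a constant $\chi(\sigma) \geq 0$. The proof of the following criterion uses the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88}.

\begin{lem}\label{lem:zerospeed}
Suppose that for each $k$ there is a random line $L \subset \overline F{}^2$, defined on an extension of $\Omega$, such that
\[
I(W_k; L \mid X_0) = o(k) \quad \text{and} \quad I(W_k; \sigma(g_k) L \mid X_k) = o(k).
\]
Then $\chi(\sigma) = 0$.
\end{lem}
\begin{proof}
For $s \in \supp \mu$ and a line $\ell$ spanned by $v$, put $\beta(s, \ell) = \log (\|\sigma(s) v\| / \|v\|)$ and $\bar\beta(\xi, \ell) = \sum_s p(\xi, s) \beta(s, \ell)$. These functions are bounded, and $\beta(s^{-1}, \sigma(s) \ell) = -\beta(s, \ell)$. Let $L_l = \sigma(g_l) L$, and for $j \leq k$ set
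\begin{align*}
U_j &= \sum_{0 \leq l < j} \left( \beta(S_{l + 1}, L_l) - \bar\beta(X_l, L_l) \right), \\
U_j' &= \sum_{0 \leq l < j} \left( -\beta(S_{l + 1}, L_l) - \bar\beta(X_{l + 1}, L_{l + 1}) \right).
\end{align*}
Let $q_l$ be the conditional law of $S_{l + 1}$ given $(X_0, L, W_l)$. The expected relative entropies of $q_l$ with respect to $p(X_l, \cdot)$ sum to $I(W_k; L \mid X_0)$. By Pinsker's inequality and Cauchy-Schwarz, $\sum_{l < k} \E \| q_l - p(X_l, \cdot) \|_1 = o(k)$. Hence $U_j$ is a martingale with bounded increments, up to an error whose maximum has mean $o(k)$, and Doob's inequality gives $\E \max_j |U_j| = o(k)$. The same argument for the reversed chain, started at $(X_k, L_k)$, bounds $U_k' - U_j'$. So $\E \max_j |U_j'| = o(k)$ as well.

Let $v_0$ be a unit vector in $L$ and $v_j = \sigma(g_j) v_0$. Since
\[
U_j - U_j' = 2 \log \|v_j\| - \bar\beta(X_0, L_0) + \bar\beta(X_j, L_j),
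\]
for any $\eps > 0$ we have $e^{-\eps k} \leq \|v_j\| \leq e^{\eps k}$ for all $j \leq k$, with probability tending to $1$. On this event, choose $u_j$ with $\det(v_j, u_j) = 1$ and $\|u_j\| = \|v_j\|^{-1}$. Then $\sigma(S_j) u_{j - 1} = u_j + \alpha_j v_j$ with $|\alpha_j| \leq C e^{2 \eps k}$, so that $\sigma(g_k) u_0 = u_k + (\alpha_1 + \cdots + \alpha_k) v_k$. Thus $\|\sigma(g_k)\| \leq C' k e^{3 \eps k}$, where $C$ and $C'$ are constants, and so $\chi(\sigma) \leq 3\eps$.
\end{proof}

The map $\gamma \mapsto \gamma^i$ extends to a continuous equivariant map $x^i: \beta \Gamma \to G_i \cup \{\infty\}$. We write $x^i_l = x^i(X_l)$, and we drop the index $i$ when it is fixed. Call $i$ \emph{active} if at least one of the homomorphisms $(a, b) \mapsto a^i$, $(a, b) \mapsto b^i$ has positive exponent.

\begin{prop}\label{prop:active}
Suppose $i$ is active. Then $x_0^i \in G_i$ a.s., the two exponents have a common value $\chi_i > 0$, and the conditional law of $x^i_0$ given $\cF^+$ is a.s.\ nonatomic.
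\end{prop}
\begin{proof}
Write $F = F_i$. By ergodicity, $x_0 = \infty$ has probability $0$ or $1$. At a point $\xi$ with $x(\xi) = \infty$, the limit of $\gamma^i$ in the projective space of $\M_2(F)$ has rank one. Its image and its kernel are lines depending equivariantly on $\xi$, through $a^i$ and $b^i$ respectively. If $x_0 = \infty$ a.s., then Lemma~\ref{lem:zerospeed}, applied to these functions of $X_0$, shows that both exponents vanish. So $x_0 \in G_i$ a.s., and the exponents agree because $b_k = x_k^{-1} a_k x_0$.

By quasi-invariance and ergodicity, the law of $x_0$ is either purely atomic or nonatomic. Suppose it is purely atomic. For $y \in G_i$, the matrix $\gamma^i y^{-1}$ is nonscalar for all but finitely many $\gamma \in \Gamma$, by irreducibility. Its class therefore defines a continuous map $w_y$ from $\partial \Gamma$ to the projective space of $\M_2(F)/F1$, and we have $w_{gy}(g \xi) = a\, w_y(\xi)\, a^{-1}$ for $g = (a, b)$. As there are only countably many atoms, $w(\xi) = w_{x(\xi)}(\xi)$ is a measurable equivariant map. Each class $w(\xi)$ has one or two eigenlines in $\overline F{}^2$. Choose $L$ uniformly among those of $w(X_0)$. Both mutual informations in Lemma~\ref{lem:zerospeed} are then zero, so $\chi_i = 0$, a contradiction. Thus the law of $x_0$ is nonatomic.

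Let $E_l$ be the event that $x_l$ is an atom of its conditional law given $(S_j)_{j \leq l}$. Conditioning further on $S_1$ a.s.\ keeps the observed value an atom, and $x_1 = S_1 x_0$. So $E_0 \subset E_1$ up to a null set, and $\bP(E_0) \in \{0, 1\}$ by ergodicity. If $\bP(E_0) = 0$, then the proposition follows by reversibility.

Suppose instead that $\bP(E_0) = 1$. Given $\cF^-$, enumerate the atoms of mass at least $1/N$. Let $J \in \{1, \ldots, N\}$ be the index of $x_0$ in this list, with $J = 0$ if it is absent. Then
\[
I(W_k; x_0 \mid \cF^-) \leq \log(N + 1) + \bP(J = 0) \, k \log |\supp \mu|,
\]
and $\bP(J = 0) \to 0$ as $N \to \infty$. Together with \eqref{eq:rate} this gives
\[
I(W_k; x_0) \leq I(W_k; \cF^-) + I(W_k; x_0 \mid \cF^-) = o(k).
\]
By reversibility, $I(W_k; x_k) = o(k)$ too. Now sample $x'$ from the conditional law of $x_0$ given $W_k$, conditionally independently of the chain. This law is nonatomic, so $x' x_0^{-1}$ is a.s.\ nonscalar. Choose $L$ uniformly among its eigenlines. By \eqref{eq:info},
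\[
I(W_k; L \mid X_0) \leq I(W_k; x' \mid X_0) \leq I(W_k; x') = o(k).
\]
The line $a_k L$ is a uniformly chosen eigenline of $(g_k x') x_k^{-1}$, so in the same way $I(W_k; a_k L \mid X_k) \leq I(W_k; x_k) = o(k)$. Lemma~\ref{lem:zerospeed} again gives $\chi_i = 0$, a contradiction.
\end{proof}

\section{An entropy inequality}\label{sec:entropy}

In this section we prove the estimate on which everything else depends. It requires no hypothesis beyond irreducibility.

\begin{thm}\label{thm:kesten}
For every finitely supported symmetric probability measure $\mu$ on $\Gamma \times \Gamma$, and every Radon probability measure $m$ on $\partial \Gamma$, we have
\[
\sum_{s} \mu(s) \mathcal A(m, sm) \leq \| \lambda(\mu) \|.
\]
\end{thm}

By Lemma~\ref{lem:avez}, the theorem is a consequence of the following proposition about the chain of Section~\ref{sec:chain}.

\begin{prop}\label{prop:entropy}
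We have $\liminf_{k \to \infty} \frac 1k \left( H(g_k \mid X_0) - I(W_k; X_0) \right) \leq 0$.
\end{prop}

Before giving the proof we describe the idea. If two points $x, x' \in G_i$ both stay bounded along $W_k$, then they constrain the direction contracted by $b_k$. Lemma~\ref{lem:directions} locates this direction to full precision in two situations: when the discriminant is not too small, and when $x' - x$ almost kills the direction without being small itself. Two independent samples given $W_k$ might fall between these cases. We avoid this by choosing the scale $k$ carefully, and by sampling one point from a long future and the other from a long past.

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Fix $\eps = 1/L$, where $L \in \N$ is large enough that $2\eps < \chi_i$ for all active $i$. Fix also an integer $M \geq 2$ with $M \geq 2 L \chi_i$ for all active $i$. We let an even integer $t$ tend to infinity, and put
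\[
r_j = M^j t \quad (0 \leq j \leq L), \qquad K = 2L r_L.
\]
Constants denoted by $C$ do not depend on $\eps$ or $t$. Terms $o(t)$ and $o(1)$ are deterministic and may depend on $\eps$. We write $u \lesssim u'$ for $u \leq e^{o(t)} u'$.

\smallskip
\noindent\emph{Step 1: choice of scale.}
For active $i$, choose partitions of $\M_2(F_i)$, indexed by $j$ and becoming finer as $j$ grows, whose cells have diameter at most $C e^{-r_j}$, and such that a set of diameter at most $e^{-r_j}$ meets at most $C$ cells. Dyadic cubes or ultrametric balls will do. Let $Y_{i, j}$ be the cell containing $x^i_{K/2}$. Apply Lemma~\ref{lem:clean} to $W_K$ and the variables $Y_{i, j}$. We obtain a variable $Z$ with at most $N$ values, where $N$ does not depend on $t$. Put $A^+ = (W_K, Z)$.

Given $0 \leq j < L$, say that $i$ is \emph{rigid} on an atom of $A^+$ if $Y_{i, j + 1}$ is constant there. Say that $i$ is \emph{diffuse} on it if $Y_{i, j}$ takes each value with conditional probability at most $\eps$. On an atom satisfying the conclusion of Lemma~\ref{lem:clean}, if $i$ is neither, then $Y_{i, j}$ is constant and $Y_{i, j + 1}$ is not. As the partitions are nested, this happens for at most one $j$. We may therefore fix $j$ such that, with probability at least $1 - (n + 1)\eps$, every active $i$ is rigid or diffuse on the atom of $A^+$. Set $k = L r_j$. Then
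\[
r_j = \eps k, \qquad r_{j + 1} \geq 2 \chi_i k, \qquad t \leq k \leq K/4.
\]
Let $A^-$ be the time shift of $A^+$ by $k - K$. It consists of $S_{(k - K, k]}$ and a variable with at most $N$ values. We use the words rigid and diffuse for its atoms as well, now with reference to the time $k - K/2$. Both $A^+$ and $A^-$ determine $W_k$.

\smallskip
\noindent\emph{Step 2: the coupling.}
Sample $\omega \in \Omega$. Then, conditionally independently, sample $\omega^+$ from the atom of $A^+$ containing $\omega$, and $\omega^-$ from the atom of $A^-$ containing $\omega$. Each of the three outcomes has law $\bP$, and they have the same $W_k$. We write $X^\pm = X_0(\omega^\pm)$ and $x_l^\pm = x_l(\omega^\pm)$.

The sequence $\omega^-, A^-, A^+, \omega^+$ is a Markov chain, so by \eqref{eq:rate}
\begin{align*}
I(X^-; X^+ \mid W_k) &\leq I(S_{(k - K, 0]}; S_{(k, K]} \mid W_k) + 2 \log N \\
&= 2H(W_K) - H(W_k) - H(W_{2K - k}) + 2 \log N = o(t).
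\end{align*}
Now $H(g_k \mid X^-) - H(g_k \mid X^-, X^+) \leq I(W_k; X^+ \mid X^-)$, and so \eqref{eq:info} gives
\begin{equation}\label{eq:reduction}
H(g_k \mid X_0) - I(W_k; X_0) \leq H(g_k \mid X^-, X^+) + o(t).
\end{equation}
It remains to bound the right side by $C \eps k + o(t)$.

We will need that, for each active $i$,
\begin{equation}\label{eq:separation}
\bP \left( \|x_0^+ - x_0\| \leq 2 e^{-\eps k} \right) = o(1).
\end{equation}
To see this, let $\nu_K$ and $\nu$ be the conditional laws of $x_0$ given $W_K$ and given $\cF^+$. For $u > 0$, the conditional probability given $W_K$ of the observed value of $Z$ is at least $u$, outside an event of probability $Nu$. Hence, for $r > 0$,
\[
\bP( \|x_0^+ - x_0\| \leq r ) \leq Nu + u^{-1} \, \E \, (\nu_K \otimes \nu_K) \{ (y, y') \mid \|y - y'\| \leq r \}.
\]
By martingale convergence $\nu_K \to \nu$ weakly a.s., and $\nu$ is nonatomic by Proposition~\ref{prop:active}. Letting $t \to \infty$, then $r \to 0$, and then $u \to 0$ proves \eqref{eq:separation}.

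\smallskip
\noindent\emph{Step 3: regular outcomes.}
Let $\cT = \{ k - K, k - K/2, 0, k/2, k, K/2, K \}$. By stationarity and Kingman's theorem there is a set of outcomes of probability $1 - o(1)$, which we call \emph{regular}, on which the following holds. For $l < l'$ in $\cT$ and every $i$, both $\log \|a^i_{(l, l']}\|$ and $\log \|b^i_{(l, l']}\|$ are within $o(t)$ of $\chi_i (l' - l)$, where $\chi_i = 0$ for inactive $i$. Moreover $\|x_l^i\| \lesssim 1$ for $l \in \cT$ and active $i$.

Fix an active $i$ and write $\chi = \chi_i$. Let $l_- < l < l_+$ belong to $\cT$. Suppose two regular outcomes have the same $S_{(l_-, l_+]}$, and let $(y_u)$ and $(y'_u)$ be their trajectories in $G_i$. Then $D = \det(y_u' - y_u)$ does not depend on $u \in [l_-, l_+]$. Lemma~\ref{lem:transverse}, with $a_+ = a_{(l, l_+]}$ and $a_- = a_{(l_-, l]}^{-1}$, gives
\begin{equation}\label{eq:compare}
|D|^{1/2} \leq \| y_l' - y_l \| \lesssim |D|^{1/2} + e^{-2 \chi \min(l - l_-, \, l_+ - l)}.
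\end{equation}
The same holds with $(y_u)$ replaced by $(-y_u)$.

In Steps 4 and 5 we put $v = v_{b_k^i}$ and $\eta_i = e^{(\eps - 2\chi_i) k}$. We take $t$ large, and discard the event, of probability $o(1)$, that one of $\omega, \omega^+, \omega^-$ is not regular.

\smallskip
\noindent\emph{Step 4: the diffuse case.}
Suppose $i$ is diffuse on the atom of $A^+$. Condition on $\omega$ and $\omega^-$, and let $(y_u)$ be either $(x_u^-)$ or $(-x_u^-)$. Let $E$ be the set of regular $\omega'$ in this atom with $|\det(x_0(\omega') - y_0)| < e^{-4\eps k}$. For $\omega' \in E$, \eqref{eq:compare} on the interval $(0, k]$ gives
\[
\| x_{k/2}(\omega') - y_{k/2} \| \lesssim e^{-2 \eps k} + e^{-\chi k} \lesssim e^{-2 \eps k}.
\]
So any $\omega', \omega'' \in E$ satisfy $|\det(x_{k/2}(\omega') - x_{k/2}(\omega''))|^{1/2} \lesssim e^{-2 \eps k}$. These two outcomes have the same $W_K$, and \eqref{eq:compare} on $(0, K]$ gives $\|x_{K/2}(\omega') - x_{K/2}(\omega'')\| \lesssim e^{-2\eps k}$. This distance is less than $e^{-r_j}$ for large $t$. Thus $Y_{i, j}$ takes at most $C$ values on $E$, and $\omega^+ \in E$ has conditional probability at most $C \eps$.

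The same argument applies, with the roles of $\omega^+$ and $\omega^-$ exchanged, if $i$ is diffuse on the atom of $A^-$. We also have
\[
|\det(x_0^- v, x_0^+ v)| = |\det(x_k^- b_k v, x_k^+ b_k v)| \lesssim e^{-2 \chi k}.
\]
Hence, outside an event of probability $C\eps$, if $i$ is diffuse on either atom, then
\begin{equation}\label{eq:diffuse}
|\det(x_0^+ - x_0^-) \det(x_0^+ + x_0^-)| \geq e^{-8 \eps k} \quad \text{and} \quad |\det(x_0^- v, x_0^+ v)| \leq \eta_i.
\end{equation}

\smallskip
\noindent\emph{Step 5: the rigid case.}
Suppose $i$ is rigid on both atoms. Then $\|x^+_{K/2} - x_{K/2}\| \leq C e^{-r_{j + 1}} \leq C e^{-2 \chi k}$. Applying \eqref{eq:compare} on $(0, K]$, first with $l = K/2$ and then with $l = k$, we get $\|x_k^+ - x_k\| \lesssim e^{-2\chi k}$. In the same way, \eqref{eq:compare} on $(k - K, k]$ gives $\|x_0^- - x_0\| \lesssim e^{-2 \chi k}$. Since
\[
\|(x_0^+ - x_0) v\| = \| a_k^{-1} (x_k^+ - x_k) b_k v \| \lesssim e^{\chi k} e^{-2 \chi k} e^{-\chi k},
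\]
we obtain $\|(x_0^+ - x_0^-) v\| \lesssim e^{-2 \chi k}$. Together with \eqref{eq:separation}, this shows that outside an event of probability $o(1)$, if $i$ is rigid on both atoms, then
\begin{equation}\label{eq:rigid}
\|x_0^+ - x_0^-\| \geq e^{-\eps k} \quad \text{and} \quad \|(x_0^+ - x_0^-) v\| \leq \eta_i.
\end{equation}

\smallskip
\noindent\emph{Step 6: counting.}
For active $i$, let $V_i$ be the set of unit vectors $v \in F_i^2$ satisfying \eqref{eq:diffuse} or \eqref{eq:rigid}. This set depends only on $(X^-, X^+)$. By Lemma~\ref{lem:directions} it is covered by three sets of diameter at most $4 e^{(5 \eps - 2 \chi_i) k}$. Let $\cN = \cN(X^-, X^+)$ be the set of $(a, b) \in \Lambda$ such that $\|a^i\|, \|b^i\| \leq e^{\eps k}$ for inactive $i$, and such that for active $i$ we have
\[
v_{b^i} \in V_i, \qquad \left| \log \|b^i\| - \chi_i k \right| \leq \eps k, \qquad \| a^i \, x^i(X^-) \, (b^i)^{-1} \| \leq e^{\eps k}.
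\]
By Steps 1, 3, 4, and 5, we have $\bP(g_k \notin \cN) \leq C \eps + o(1)$.

Divide $\cN$ into at most $3^n$ classes, according to which of the covering sets contain the vectors $v_{b^i}$. Let $g = (a, b)$ and $g' = (a', b')$ belong to the same class. In an active coordinate, \eqref{eq:product} gives $\|b' b^{-1}\| \leq 6 e^{7 \eps k}$. Since $a' a^{-1} = (g' x_0^-) \, b' b^{-1} (g x_0^-)^{-1}$, we also get $\|a' a^{-1}\| \leq 6 e^{9 \eps k}$. In an inactive coordinate both norms are at most $e^{2 \eps k}$. By \eqref{eq:count} it follows that $|\cN| \leq C e^{C \eps k}$, and so
\begin{align*}
H(g_k \mid X^-, X^+) &\leq \log 2 + \log (C e^{C \eps k}) + \bP(g_k \notin \cN) \, k \log |\supp \mu| \\
&\leq C' \eps k + o(t),
\end{align*}
with $C'$ independent of $\eps$. By \eqref{eq:reduction}, the lower limit in the proposition is at most $C' \eps$, and $\eps$ was arbitrarily small.
\end{proof}

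\section{The Akemann-Ostrand property}\label{sec:AO}

For a finite subset $B$ of a group, let $N(B)$ be the least constant such that $\|\lambda(f)\| \leq N(B) \|f\|_2$ for all $f$ supported in $B$. The group has the rapid decay property if it has a proper length function for which $N(B)$, with $B$ the ball of radius $r$, is bounded by a polynomial in $r$. For $B \subset \Gamma$ we have
\begin{equation}\label{eq:tensor}
N(B \times B) \leq N(B)^2.
\end{equation}
Indeed, given functions $f$ on $B \times B$ and $u$ on $\Lambda$, put $\tilde f(y) = \|f(\cdot, y)\|_2$ and $\tilde u(y) = \|u(\cdot, y)\|_2$. Then $\|(f * u)(\cdot, y)\|_2 \leq N(B) (\tilde f * \tilde u)(y)$, and we apply the bound once more.

\begin{thm}\label{thm:AO}
Let $\Gamma < \SL_2(F_1) \times \cdots \times \SL_2(F_n)$ be an irreducible discrete subgroup. Suppose that $n \leq 2$ or that $\Gamma$ has the rapid decay property. Then, for every nondegenerate covariant representation $(\pi, U)$ of the action of $\Gamma \times \Gamma$ on $C(\partial \Gamma)$, the unitary representation $U$ is weakly contained in the regular representation of $\Gamma \times \Gamma$. In particular, $\Gamma$ has (AO).
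\end{thm}

We first prove two lemmas.

\begin{lem}\label{lem:l2}
Let $(\pi, U)$ be as above, let $\zeta$ be a unit vector, and put $\varphi(g) = \langle U_g \zeta, \zeta \rangle$. Then $\sum_{g \in B} |\varphi(g)|^2 \leq N(B)^2$ for every finite set $B \subset \Lambda$.
\end{lem}
\begin{proof}
Let $m$ be the spectral measure of $\zeta$ for $\pi$, so that $gm$ is that of $U_g \zeta$. For strictly positive $f \in C(\partial \Gamma)$ we have $|\varphi(g)| \leq \|\pi(f^{1/2}) \zeta\| \|\pi(f^{-1/2}) U_g \zeta\|$. Hence $|\varphi(g)| \leq \mathcal A(m, gm)$ by \eqref{eq:hellinger}. Since $|\varphi(g^{-1})| = |\varphi(g)|$, Theorem~\ref{thm:kesten}, applied to a multiple of the symmetrization of $u$, shows that $\sum_g u(g) |\varphi(g)| \leq \|\lambda(u)\|$ for every finitely supported $u \geq 0$. Now take $u = |\varphi| 1_B$.
\end{proof}

The group $\SL_2(\Z[1/p])$ does not have rapid decay. The next lemma provides a substitute, by a version of the centroid method of Chatterji and Ruane \cite{CR05} and Sapir \cite{Sap15}.

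\begin{lem}\label{lem:RD}
Suppose $n = 2$. Let $\Sigma \subset \Gamma$ be finite and $R \geq 1$. Let $B_j$ be the set of products $s_1 \cdots s_j$ of elements of $\Sigma$ in which every subproduct $s_l s_{l + 1} \cdots s_{l'}$ has first coordinate of norm at most $R$. Then $N(B_j)$ is bounded by a polynomial in $j$.
\end{lem}
\begin{proof}
Let $\Gamma$ act through $G_2$ on hyperbolic $3$-space or on the Bruhat-Tits tree, with base point $o$ and with metric normalized by $d(o, \gamma o) = 2 \log \|\gamma^2\|$, where $\gamma^2$ is the second coordinate. We take $j \geq 2$, and constants $C$ do not depend on $j$. For $y \in \Gamma$, let $E(y)$ be the set of $\gamma \in \Gamma$ with
\[
\|\gamma^1\| \leq R, \qquad d(o, \gamma o) \leq Cj, \qquad d(\gamma o, [o, yo]) \leq C \log j.
\]
The points $\gamma o$ are covered by $O(j)$ balls of radius $O(\log j)$. So \eqref{eq:count} shows that $|E(y)| \leq P(j)$ for a polynomial $P$ that does not depend on $y$.

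For each $a \in B_j$ fix an expression $a = s_1 \cdots s_j$ as in the statement. By hyperbolicity, every point of $[o, ao]$ is within $C \log j$ of some $s_1 \cdots s_l o$ \cite[Proposition III.H.1.6]{BH99}. Given $y \in \Gamma$, apply this to a point of $[o, ao]$ at bounded distance from the other two sides of the triangle $(o, ao, ayo)$. If $C$ is large enough, we obtain a factorization $a = a_1 a_2$, where $a_1$ is an initial subproduct, with $a_1 \in E(ay)$ and $a_2^{-1} \in E(y)$. The map $(a, y) \mapsto (a_1, a_2, a_2 y)$ is injective.

Let $f, u, w \geq 0$ be in $\ell^2 \Gamma$, with $f$ supported in $B_j$. Put $\mathbf f(a_1, a_2) = f(a_1 a_2)$ if $a_1$ is an initial subproduct of the chosen expression for $a_1 a_2$. Put $\mathbf u(a_2, z) = u(a_2^{-1} z)$ if $a_2^{-1} \in E(a_2^{-1} z)$, and $\mathbf w(a_1, z) = w(a_1 z)$ if $a_1 \in E(a_1 z)$. Let all other entries be zero. Then
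\begin{align*}
\sum_{a, y} f(a) u(y) w(ay) &\leq \sum_{a_1, a_2, z} \mathbf f(a_1, a_2) \mathbf u(a_2, z) \mathbf w(a_1, z) \leq \|\mathbf f\|_2 \|\mathbf u\|_2 \|\mathbf w\|_2 \\
&\leq (j + 1)^{1/2} P(j) \|f\|_2 \|u\|_2 \|w\|_2. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AO}]
Let $f \in \C \Lambda$ be self-adjoint. It is enough to show that $\|U(f)\| \leq \|\lambda(f)\|$.

Suppose first that $\Gamma$ has rapid decay. The power $f^{*j}$ is supported in $B \times B$ for a ball $B$ of radius $O(j)$, and $\|f^{*j}\|_2 \leq \|\lambda(f)\|^j$. By Lemma~\ref{lem:l2}, \eqref{eq:tensor}, and Cauchy-Schwarz, $|\langle U(f)^j \zeta, \zeta \rangle|$ is at most a polynomial in $j$ times $\|\lambda(f)\|^j$. So the spectral measure of every vector $\zeta$ for $U(f)$ is supported in $[-\|\lambda(f)\|, \|\lambda(f)\|]$, as required.

Now suppose $n = 2$. This includes the case $n = 1$, by embedding diagonally. Since $\Gamma$ is discrete, the closed invariant sets $\{x^1 = \infty\}$ and $\{x^2 = \infty\}$ cover $\partial \Gamma$. Splitting the representation and using symmetry, we may assume that the spectral resolution $\mathsf E$ of $\pi$ is concentrated on $\{x^1 = \infty\}$. Let $G = G_1 \times G_1$, and write $g^1 \in G$ for the image of $g \in \Lambda$. The image and kernel lines from the proof of Proposition~\ref{prop:active} give a continuous equivariant map from $\{x^1 = \infty\}$ to $G/Q$, where $Q$ is a product of two Borel subgroups.

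We claim that $U$ is weakly contained in $V_g = U_g \otimes \lambda_G(g^1)$. As $Q$ is amenable, there are unit vectors $\psi_l \in L^2(G)$ that are asymptotically $Q$-invariant, uniformly on compact sets. Take a Borel section $\varsigma: G/Q \to G$ with relatively compact range, and view $\psi_l(\xi) = \lambda_G(\varsigma(\xi)) \psi_l$ as a function on $\{x^1 = \infty\}$. Then $\sup_\xi \|\lambda_G(g^1) \psi_l(\xi) - \psi_l(g\xi)\| \to 0$ for each $g \in \Lambda$. Hence the isometries $\zeta \mapsto \int d\mathsf E(\xi) \zeta \otimes \psi_l(\xi)$ asymptotically intertwine $U$ and $V$, proving the claim.

It now suffices to show that $T = 1_D V(f) 1_D$ has norm at most $\|\lambda(f)\|$ for each compact set $D \subset G$. For $y \in D$, let $P_y$ be the projection of $\ell^2 \Lambda$ onto $\ell^2 \{ g \mid g^1 y \in D \}$, and put $c_y = (P_y \lambda(f) P_y)^j \delta_e$. Expanding $T^j$, we find that for every unit vector $\zeta$ and every $\psi \in L^\infty(D)$,
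\[
\langle T^j (\zeta \otimes \psi), \zeta \otimes \psi \rangle = \int_D \sum_{g \in \Lambda} c_y(g) \langle U_g \zeta, \zeta \rangle \, \psi(y) \overline{\psi(g^1 y)} \, dy.
\]
We have $\|c_y\|_2 \leq \|\lambda(f)\|^j$. Each $g$ in the support of $c_y$ is a product of $j$ elements of $\supp f$ whose consecutive subproducts all have image in $D D^{-1}$. So $c_y$ is supported in $B_j \times B_j$, with $B_j$ as in Lemma~\ref{lem:RD} for some $\Sigma$ and $R$ depending only on $f$ and $D$. By Lemmas~\ref{lem:l2} and \ref{lem:RD}, and \eqref{eq:tensor}, the integral is at most a polynomial in $j$ times $\|\lambda(f)\|^j$. The vectors $\zeta \otimes \psi$ are total in the range of $1_D$, so $\|T\| \leq \|\lambda(f)\|$.

Finally, a faithful unital representation of $\B(\ell^2 \Gamma)/\K(\ell^2 \Gamma)$ gives a covariant representation of $C(\partial \Gamma) = \ell^\infty \Gamma / c_0 \Gamma$, in which $U_{(a, b)}$ is the image of $\lambda_a \rho_b$. Weak containment of this $U$ in the regular representation is exactly (AO).
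\end{proof}

\section{Solid lattice factors that are not biexact}\label{sec:solid}

Let $M$ be a tracial von Neumann algebra and $\cU$ a nonprincipal ultrafilter on $\N$. By \cite[Theorem 7.20]{DP23}, $M$ satisfies (W$^*$AO) if and only if the $M$-bimodule $L^2(M^{\cU}) \ominus L^2 M$ is weakly contained in the coarse bimodule. We may take this as the definition. The algebra $M$ is $\cU$-solid if every von Neumann subalgebra $P \subset M$ with $P' \cap M^{\cU}$ diffuse is amenable. From now on we allow $F_i = \R$ again.

\begin{thm}\label{thm:solid}
Let $\Gamma$ be as in Theorem~\ref{thm:AO}. Then $\Gamma$ is exact, and $M = L\Gamma$ satisfies (W$^*$AO) and is solid and $\cU$-solid. If moreover $n \geq 2$ and $\Gamma$ is a lattice, then neither $\Gamma$ nor $L\Gamma$ is biexact.
\end{thm}
\begin{proof}
The group $\Gamma$ acts amenably on the product of the projective lines over the fields $F_i$ \cite[Theorem 5.4.1]{BO08}, so it is exact.

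Let $\cH = L^2(M^{\cU}) \ominus L^2 M$. The vectors represented by bounded sequences $(y_l)_l$ in $M$ with weak limit zero along $\cU$ are dense in $\cH$. For such a sequence, the functional $T \mapsto \lim_{l \to \cU} \langle T \hat y_l, \hat y_l \rangle$ vanishes on compact operators. By Theorem~\ref{thm:AO}, the representation of $C^*_\lambda \Gamma \odot C^*_\rho \Gamma$ on $\cH$ is therefore continuous for the minimal norm. A binormal representation of the algebraic tensor product of two von Neumann algebras is min-continuous as soon as it is so on the tensor product of two weakly dense ${\rm C}^*$-subalgebras, one of which is exact \cite[Lemma 9.2.9 and Theorem 9.3.1]{BO08}. Thus $\cH$ is weakly contained in the coarse bimodule, which is (W$^*$AO).

Suppose $P \subset M$ commutes with a unitary $u \in M^{\cU}$ such that $E_M(u) = 0$. Then $u$ generates a copy of the trivial $P$-bimodule inside $\cH$, and so $P$ is amenable. If $P$ is the relative commutant of a diffuse algebra $A \subset M$, then a weakly null sequence of unitaries in $A$ gives such a $u$. If $P' \cap M^{\cU}$ is diffuse, then such a $u$ is constructed in the proof of \cite[Theorem 6.9]{DP23}. Hence $M$ is solid and $\cU$-solid.

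Finally, suppose $n \geq 2$ and $\Gamma$ is a lattice. Choose lattices $\Gamma_i < G_i$. They are nonamenable, so $L(\Gamma_1 \times \cdots \times \Gamma_n)$ is not solid and $\Gamma_1 \times \cdots \times \Gamma_n$ is not biexact. This group is measure equivalent to $\Gamma$, as both are lattices in $G_1 \times \cdots \times G_n$. So $\Gamma$ is not biexact by \cite{Sa09}, and $L\Gamma$ is not biexact by \cite[Theorem 6.2]{DP23}.
\end{proof}

\begin{cor}\label{cor:examples}
Let $\Gamma$ be $\SL_2(\Z[1/p])$, or $\SL_2(\mathcal O)$ with $\mathcal O$ the ring of integers of a real quadratic field, or an irreducible cocompact lattice in $\SL_2(F_1) \times \cdots \times \SL_2(F_n)$ with $n \geq 2$. Then $\Gamma$ is exact and has (AO), but is not biexact. The algebra $L\Gamma$ is weakly exact, satisfies (W$^*$AO), and is solid, but is not biexact.
\end{cor}
\begin{proof}
The first two groups are irreducible lattices in $\SL_2(\R) \times \SL_2(\Q_p)$ and in $\SL_2(\R) \times \SL_2(\R)$. A cocompact lattice acts properly and cocompactly on a finite product of hyperbolic spaces and locally finite trees, and such groups have rapid decay by Chatterji's theorem \cite{Ch03}. So Theorems~\ref{thm:AO} and \ref{thm:solid} apply. Weak exactness holds because $C^*_\lambda \Gamma$ is exact \cite[Chapter 14]{BO08}.
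\end{proof}

The first two families consist of finitely presented linear groups \cite{BS76}. For all of the groups in the corollary, the multiplication map on $C^*_\lambda \Gamma \otimes C^*_\rho \Gamma$ is a $*$-homomorphism into the Calkin algebra that has no u.c.p.\ lift, by \cite[Lemma 15.1.4]{BO08}.

\begin{cor}
Neither (AO), nor (W$^*$AO) for the group von Neumann algebra, nor solidity of the group von Neumann algebra is invariant under measure equivalence, even among finitely presented ICC groups.
\end{cor}
\begin{proof}
The reduced ${\rm C}^*$-algebra and the von Neumann algebra of the ICC group $\PSL_2(\Z[1/p])$ are direct summands of those of $\SL_2(\Z[1/p])$. So this group inherits all three properties. Both $\SL_2(\R)$ and $\SL_2(\Q_p)$ contain finitely generated free lattices, and hence $\PSL_2(\Z[1/p])$ is measure equivalent to $\mathbb F_2 \times \mathbb F_2$. The latter group is exact and its factor is not solid, so it has none of the three properties.
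\end{proof}

\begin{rem}
Theorem~\ref{thm:kesten} and Lemma~\ref{lem:l2} hold for all irreducible $\Gamma$, and so for every finitely generated subgroup of $\SL_2$ over a global field. It is natural to ask whether all such groups have (AO). What is missing is an analog of Lemma~\ref{lem:RD} when two or more coordinates are unbounded. The proof of that lemma uses that a path passes close to every point of the geodesic joining its endpoints, and this fails in a product of hyperbolic spaces.
\end{rem}

\end{document}
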